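# The Zabrodin–Wiegmann expansion for determinantal Coulomb gases with arbitrary smooth droplets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured large-$N$ expansion, through the constant term, of the free energy of the planar determinantal Coulomb gas for every smooth non-critical potential. The droplet may have any number of components and holes. The coefficient of $\log N$ is given by the Euler characteristic, the constant term contains the determinant of the exterior Laplacian, and a disconnected droplet contributes a Riemann theta function. We prove the corresponding formula on every compact Riemann surface.

## 1. Introduction

### 1.1 The problem and previous results

For a potential $Q:\mathbb C\to(-\infty,\infty]$ let
$$Z_N=\int_{\mathbb C^N}\prod_{i<j}|z_i-z_j|^2\prod_i e^{-NQ(z_i)}\,dA(z_i),\qquad dA=\frac{dx\,dy}{\pi}.$$
Let $\sigma$ be the probability measure minimising $\iint\log\frac1{|z-w|}\,d\sigma d\sigma+\int Q\,d\sigma$, and let $I$ be the minimum. The *droplet* is $S=\operatorname{supp}\sigma$.

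Jancovici, Manificat and Pisani [JMP] predicted that $\log(Z_N/N!)$ contains the term $-\frac{\chi(S)}{12}\log N$. Zabrodin and Wiegmann [ZW] predicted that its constant term contains $-\frac12\log\det\Delta_{\mathbb C\setminus S}$. For disconnected droplets an oscillating term is also expected [By]. The best previous results are as follows.

* For general $Q$, the expansion is known through order $N$ (Leblé–Serfaty [LS]), with a power saving in the error [BBNY].
* For radial $Q$, it is known through the constant term (Byun–Kang–Seo [BKS]; Ameur–Charlier–Cronvall [ACC] for concentric annuli).
* It is known for some explicit non-radial families: quadratic potentials with one point charge and a connected droplet (Byun–Seo–Yang [BSY], Byun–Yang–Yoo [BYY]), and lemniscate potentials (Byun [By]). Rougerie [Ro] computes free energy differences for small, well separated holes.
* It is known when the gas fills a closed surface, so that there is no edge ([KMMW], [SY], and Bourgoin [Bo]).

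### 1.2 Results

We write $\Delta=\partial_x^2+\partial_y^2$ and regard $\Delta f$ and $|\nabla f|^2$ as measures, using $dx\,dy$. They are then conformally invariant. Determinants are zeta-regularised determinants of positive Laplacians, with Dirichlet conditions if there is a boundary. A prime omits the kernel.

A *smooth droplet* in a compact connected Riemann surface $X$ is a nonempty compact two-dimensional submanifold $S$ with $C^\infty$ boundary $\Gamma$. In the planar case $X=\widehat{\mathbb C}$. Let $S_1,\dots,S_\ell$ be its components and put $\chi=\chi(S)$. The curvature $k$ of $\Gamma$ and the outward derivative $\partial_n$ refer to $S$.

Let $f^S$ be the continuous function equal to $f$ on $S$ and harmonic on $X\setminus S$. With $\omega_j=(1_{S_j})^S$, define for $i,j<\ell$
$$\mathsf C_{ij}=\frac1{4\pi}\int_X\nabla\omega_i\cdot\nabla\omega_j,\qquad \mathsf m_j(f)=\frac1{4\pi}\int_X\nabla\omega_j\cdot\nabla f^S .$$
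Let $\mathsf p$ be the centred Gaussian density on $\mathbb R^{\ell-1}$ with covariance $\mathsf C$. By Poisson summation,
$$\Theta(x):=\sum_{\mathbf n\in\mathbb Z^{\ell-1}}\mathsf p(\mathbf n-x)=\sum_{\mathbf k\in\mathbb Z^{\ell-1}}e^{-2\pi^2\mathbf k\cdot\mathsf C\mathbf k+2\pi i\,\mathbf k\cdot x}$$
is a Riemann theta function. For $\ell=1$ we have $\Theta=1$.

For $S\subset\mathbb C$ we normalise the exterior determinant relative to the unit disc $\mathbb D$:
$$\mathcal D(S)=\frac{\det\Delta_{\widehat{\mathbb C}\setminus S}}{\det\Delta_{\widehat{\mathbb C}\setminus\overline{\mathbb D}}\ (\det\Delta_{\mathbb D})^{1-\chi}}.$$
Here $\widehat{\mathbb C}$ carries a smooth conformal metric $g_0$ that is Euclidean on a large disc containing $S\cup\overline{\mathbb D}$. By (4) below, the choice of $g_0$ does not matter.

**Theorem 1.** *Let $Q$ be lower semicontinuous, finite on some open set, and satisfy $\liminf_{z\to\infty}Q/\log|z|^2>1$. Assume that:*

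1. *$S$ is a smooth droplet;*
2. *$Q$ is $C^\infty$ and $\Delta Q>0$ near $S$;*
3. *the function $R=Q-2\int\log|\cdot-w|\,d\sigma(w)-\mathrm{const}$, normalised to vanish on $S$, is strictly positive off $S$.*

*Put $u=\frac12\log(\Delta Q/4)$ and $\boldsymbol\tau=(\sigma(S_j))_{j<\ell}$. Then*
$$\begin{aligned}\log\frac{Z_N}{N!}={}&-IN^2-\frac N2\log\frac N{2\pi}-N\!\int u\,d\sigma-\frac{\chi}{12}\log N+\chi\,\zeta'(-1)-\frac12\log\mathcal D(S)\\&+\frac1{12\pi}\int_S|\nabla u|^2+\frac1{8\pi}\int_{\mathbb C\setminus S}|\nabla u^S|^2-\frac1{12\pi}\int_\Gamma ku\,ds-\frac1{16\pi}\int_\Gamma\partial_nu\,ds\\&+\log\Theta\big(N\boldsymbol\tau-\mathsf m(u)\big)+o(1).\end{aligned}$$
*If $S$ is connected, the error is $O(1/N)$.*

No symmetry, analyticity or restriction on the topology is assumed. For general potentials, even the $\log N$ term for a simply connected droplet is new. We do not treat singular boundaries or other temperatures.

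We deduce Theorem 1 from an invariant statement. Let $X$ have genus $\gamma$ and a smooth metric $g=e^{2u}|dz|^2$. Put $\Delta_g=e^{-2u}\Delta$, $\mu=e^{2u}dA$ and $\mu_S=1_S\mu$.

A *confinement* for $S$ is a Borel function $R:X\to[0,\infty]$ such that:

* $R=0$ on $S$, and $R$ has a positive lower bound outside each neighbourhood of $S$;
* on the outer side of $\Gamma$, $R$ is smooth up to $\Gamma$, with $R=\partial_nR=0$ on $\Gamma$, and $\Delta_gR-4$ vanishes to infinite order on $\Gamma$.

Let $G$ be a symmetric Green function, so $\Delta G(\cdot,w)=2\pi(\delta_w-\alpha)$ for a smooth probability measure $\alpha$. Write $G_p=G(\cdot,p)$ and $G*\nu=\int G_w\,d\nu(w)$. Define $\mathcal E(\nu)=\iint G\,d\nu\,d\nu$, using on the diagonal the value
$$G_g(z)=\lim_{w\to z}\big(G(z,w)-\log d_g(z,w)\big).$$
If $\nu(X)=0$, then $\mathcal E(\nu)$ does not depend on the choice of $G$.

For smooth real $f$, and real $N$ such that $n=N\mu(S)$ is an integer, set
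$$\mathcal Z_N(X,S,f)=\frac1{n!}\int_{X^n}e^{\mathcal E(\nu)+\nu(f)-N\sum R(z_i)}\,d\mu^n,\qquad \nu=\sum_{i=1}^n\delta_{z_i}-N\mu_S.\tag{1}$$
Finally, let
$$\mathcal P(X,S)=\frac12\log\frac{2\det{}'\Delta_X}{\operatorname{Area}(X)\det\Delta_{X\setminus S}},$$
$$\kappa=\zeta'(-1)-\tfrac38-\tfrac12\log\det\Delta_{\mathbb D}=2\zeta'(-1)-\tfrac16+\tfrac1{12}\log2+\tfrac14\log\pi.\tag{2}$$
The value of $\det\Delta_{\mathbb D}$ used here is from [Wei].

**Theorem 2.** *For every smooth droplet and confinement, with $\boldsymbol\tau=(\mu(S_j))_{j<\ell}$,*
$$\begin{aligned}\log\mathcal Z_N(X,S,f)={}&\frac n2\log\frac{2\pi}N-\frac\chi{12}\log N+\kappa\chi+\mathcal P(X,S)+\frac3{16\pi}\int_\Gamma k\,ds\\&+\frac1{8\pi}\int_S\Delta f+\frac1{8\pi}\int_X|\nabla f^S|^2+\log\Theta\big(N\boldsymbol\tau+\mathsf m(f)\big)+o(1),\end{aligned}\tag{3}$$
*where $k$, $ds$ and the determinants are those of $g$.*

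The dependence on $f$ gives the asymptotic Laplace transform of every smooth linear statistic. This extends the central limit theorem of [AHM] and the discrete Gaussian laws of [ACC] to all smooth droplets.

### 1.3 Method

We start from the idea of [Bo]. By bosonization, the Coulomb integrand on a closed surface is an average over the Jacobian of squared Slater determinants. Hence estimates on holomorphic sections that are uniform in the line bundle pass to the gas.

To bring an edge within reach of this idea, we cap each component of the droplet to a closed surface (§3). We then reopen each hole by moving particles, one at a time, onto a point of the cap (§4). The cap is chosen so that the hole grows smoothly, following the designer Hele-Shaw flows of Ross and Witt Nyström [RW]. The one-particle estimate adapts ideas of Hedenmalm and Wennman [HW, He].

Finally we recouple the components by a Gaussian integral (§§5–6), as is done for one-dimensional multi-cut models in [Sh, BG].

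## 2. Tools

We use the Polyakov–Alvarez formula [OPS]. With $K$ the Gaussian curvature of $g$,
$$\log\frac{\det\Delta_{\Omega,e^{2v}g}}{\det\Delta_{\Omega,g}}=-\frac1{12\pi}\int_\Omega\big(|\nabla v|^2+2Kv\,d\mathrm{Area}\big)-\frac1{6\pi}\int_{\partial\Omega}kv\,ds-\frac1{4\pi}\int_{\partial\Omega}\partial_nv\,ds.\tag{4}$$
Here $k$ and $\partial_n$ refer to $\Omega$. On a closed surface the same formula holds for $\det'\Delta/\mathrm{Area}$. In particular, the right side of (3) is unchanged if $g$ and $f$ are modified off $S$.

Given a disc $O\subset X$, any smooth measure agrees outside $O$ with $\Delta b$ for some smooth function $b$ on $X$. We use this fact without further comment.

**Lemma 3 (localisation).** *Changing $g$ and $f$ smoothly off $S$, or changing the confinement, multiplies $\mathcal Z_N$ by $1+O(N^{-\infty})$.*

*Proof.* Fix $z_2,\dots,z_n$ and regard $\phi=\mathcal E(\nu)$ as a function of $z_1$. Then $\Delta\phi\ge-4\pi N\mu_S-C\mu$. So for a fixed smooth $b$, the function $\phi+b$ is subharmonic off $S$, and it attains its maximum at some $z_*\in S$.

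On the disc of radius $N^{-1/2}$ about $z_*$ we have $NR\le C$ and $\Delta\phi\ge-CN\mu$. The sub-mean value inequality therefore gives
$$\sup_X e^{\phi}\le CN\int e^{\phi+f-NR}\,d\mu .$$
Thus the conditional density of $z_1$ is at most $CNe^{-NR}$.

It follows that, for either set of data, all particles lie within $N^{-1/3}$ of $S$ with probability $1-O(N^{-\infty})$. On this event the two integrands agree up to a factor $1+O(N^{-\infty})$, because the data have the same Taylor series along $\Gamma$. ∎

### Bosonization and averaging

From now on $\alpha$ is the Arakelov measure (the round measure if $\gamma=0$), and $G*\alpha=0$. Line bundles carry admissible metrics, so that $\Delta\log\|s\|=2\pi(\operatorname{div}s-\alpha\deg L)$ for holomorphic sections $s$. We recall two facts from [Fa, Fay]. The first is
$$\Delta(G_g+u)=4\pi(\gamma-1)\alpha.\tag{5}$$
The second is the bosonization formula. If $\deg L=n+\gamma-1$ with $n>\gamma$, and $s_1,\dots,s_n$ is a basis of $H^0(L)$, then
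$$\|\det s_i(z_j)\|^2=c\;\vartheta\Big(L-\sum z_i\Big)\,e^{2\sum_{i<j}G(z_i,z_j)}.\tag{6}$$
Here $c>0$ does not depend on the points, and $\vartheta$ is the function $\|\theta\|^2$ on $\mathrm{Pic}^{\gamma-1}$, normalised to have mean one. For $\gamma=0$, $\vartheta=1$.

For a nonzero measure $w$ with bounded density, put
$$\mathcal G(L,w)=\frac1{n!}\int\vartheta\Big(L-\sum z_i\Big)e^{2\sum_{i<j}G(z_i,z_j)}\,dw^n=c^{-1}\det\big(\langle s_i,s_j\rangle_{L^2(w)}\big).$$
Averaging over $L$ as in [Bo] gives
$$\frac1{n!}\int e^{2\sum_{i<j}G(z_i,z_j)}\,dw^n=\int_{\mathrm{Pic}^{n+\gamma-1}}\mathcal G(L,w)\,dL.\tag{7}$$
In particular, the gas is a mixture of determinantal processes.

**Lemma 4 (removing a particle).** *For $p\in X$,*
$$\mathcal G(L,w)=h(L,w,p)\,\mathcal G(L-p,e^{2G_p}w),$$
*where*
$$h(L,w,p)=\min\Big\{\int\|s\|^2dw:\ s\in H^0(L),\ \|s(p)\|=1\Big\}.$$

*Proof.* Choose $s_1,\dots,s_{n-1}$ vanishing at $p$, and $\|s_n(p)\|=1$. Put $z_n=p$ in (6) and integrate over the other points. This shows that $c\,\mathcal G(L-p,e^{2G_p}w)$ is the Gram determinant of $s_1,\dots,s_{n-1}$. The ratio of the two Gram determinants is $h$. ∎

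**Lemma 5 ($\bar\partial$-correction).** *Let $S'$ be a compact set containing a fixed disc $O$, and suppose $\deg L=N\mu(S')+O(1)$. Put $|s|^2=\|s\|^2e^{-2NG*\mu_{S'}}$. Let $s_0$ be a Lipschitz section such that $\bar\partial s_0$ is supported in $S'$, at distance at least $c_0>0$ from $p$. For large $N$ there is $s\in H^0(L)$ with $s(p)=s_0(p)$ and*
$$\int|s-s_0|^2d\mu\le\frac CN\int|\bar\partial s_0|^2d\mu,$$
*uniformly in $L$, $S'$ and $p$.*

*Proof.* Take a fixed smooth $b$ with $\Delta_gb$ sufficiently large outside $O$. The singular metric $|\cdot|^2e^{-2G_p-b}$ induces on $L\otimes K_X^{-1}$ a curvature that is at least $c\mu$ everywhere and at least $cN\mu$ on $S'$. The Hörmander–Demailly estimate [De] solves $\bar\partial v=\bar\partial s_0$ with
$$\int|v|^2e^{-2G_p}d\mu\le \frac CN\int|\bar\partial s_0|^2e^{-2G_p}d\mu .$$
Since $v$ is holomorphic near $p$ and $e^{-2G_p}$ is not integrable there, $v(p)=0$. Take $s=s_0-v$. ∎

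## 3. Closed surfaces

We first prove (3) for $S=X$. This is essentially the setting of [KMMW, Bo]. We include the computation because we need our normalisation, and because for $\gamma\ge2$ our coefficient of $\int|\nabla v|^2$ in Step 3 differs from the one printed in [Bo].

**Step 1: dependence on $f$ and $g$.** The scaling $(g,N)\mapsto(\lambda g,N/\lambda)$ adds $\frac n2\log\lambda$ to both sides of (3). So we may assume $\mu(X)=1$ and $N=n$.

We use the Bergman kernel expansion [MM]. For local weights $e^{-NW+\phi}d\mu$ with $\Delta_gW=4$, the one-point density with respect to $\mu$ is
$$N+\tfrac14(K-\Delta_g\phi)+\tfrac1N\Delta_g\big(\tfrac1{24}K-\tfrac1{32}\Delta_g\phi\big)+O(N^{-2}).$$
This is uniform over compact families of metrics and twisting bundles, hence uniform in $L$.

Our one-particle weight is $w=e^{G_g-2NG*\mu+f}\mu$. By (5), it corresponds to $\phi=f-u$. Averaging with (7) gives
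$$\mathbb E\nu=\big(-\tfrac14\Delta_gf+O(N^{-1})\big)\mu,\qquad\text{and}\qquad \mathbb E\nu=\Big(\frac{\Delta_gK}{96N}+O(N^{-2})\Big)\mu\quad\text{if }f=0.$$
Integrating the first formula along the path $tf$ yields the term $\frac1{8\pi}\int|\nabla f|^2$.

Now take $f=0$ and a path of metrics of mass one, so that $\dot\mu=2\dot u\mu$. Then
$$\frac d{dt}\log\mathcal Z_N=\mathbb E\,\nu\big(\dot u-2NG*\dot\mu\big)=-\frac1{12}\int K\dot u\,d\mu+O(N^{-1}).$$
By (4), the main term is the derivative of $\mathcal P(X,X)$. So, up to $O(1/N)$, it suffices to check (3) for one pair $(g,f)$ on each surface.

**Step 2: the sphere.** Take $e^{u}=(1+|z|^2)^{-1}$ and $f=0$. Monomials are orthogonal, and $\mathcal Z_N=e^{N^2/2}\prod_{j<N}j!\,(N-1-j)!/N!$. Hence
$$\log\mathcal Z_N=\tfrac N2\log\tfrac{2\pi}N-\tfrac16\log N+2\zeta'(-1)-\tfrac1{12}+O(N^{-1}).$$
The area is $\pi$ and $\det'\Delta=4^{-2/3}e^{1/2-4\zeta'(-1)}$. By (2), this is (3), with error $O(1/N)$.

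**Step 3: any genus.** Let $g$ have area form $\alpha$, and put $v=G_g$. Then $e^{2v}g$ is the Arakelov metric. Put $d=n+\gamma-1$ and $\square=2\bar\partial^*\bar\partial$ on $L$. By (5),
$$S_L:=\int\big(|\nabla v|^2+2Kv\,d\alpha\big)=4\pi\chi\,\alpha(v)-\int|\nabla v|^2 .$$
We use three published formulas, in which $c_1,c_2$ are absolute constants.

* The bosonization constant ([Fay, We], integrated as in [Bo, §7]):
$$\mathcal G(L,e^{2v}\alpha)=2^{\gamma/2}(2\pi)^de^{c_1\chi}\Big(\frac{\det'\Delta_{\rm Ar}}{\mathrm{Area}_{\rm Ar}}\Big)^{1/2}\det{}'\square_{\rm Ar}.$$
* The Quillen anomaly formula [BGS]:
$$\log\frac{\mathcal G(L,e^{2v}\alpha)}{\det'\square_{\rm Ar}}-\log\frac{\mathcal G(L,\alpha)}{\det'\square_g}=d\,\alpha(v)+\frac{S_L}{12\pi}.$$
* Finski's expansion [Fi], which is uniform in $L$:
$$\log\det{}'\square_g=-\tfrac d2\log(2d)-\tfrac\chi3\log d+c_2\chi+o(1).$$

For $f=-v$ we have $N=\pi n$ and $\mathcal Z_N=\pi^{-n}e^{n\alpha(v)}\int\mathcal G(L,\alpha)\,dL$. Combining the three formulas with (4) gives
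$$\log\mathcal Z_N=\tfrac n2\log\tfrac{2\pi}N-\tfrac\chi{12}\log N+c_3\chi+\mathcal P(X,X)+\tfrac1{8\pi}\int|\nabla v|^2+o(1),$$
with $c_3$ absolute. This includes $\gamma=0$, so Step 2 gives $c_3=\kappa$. ∎

## 4. Opening a hole

**Proposition 6.** *Suppose that a component $D$ of $X\setminus S$ is a disc, and put $S^+=S\cup D$. Then*
$$\begin{aligned}\log\frac{\mathcal Z_N(X,S^+,f)}{\mathcal Z_N(X,S,f)}={}&\frac n2\log\frac{2\pi}N-\frac1{12}\log N+\kappa+\frac12\log\det\Delta_D+\frac3{16\pi}\int_{\partial D}k\,ds\\&+\frac1{8\pi}\int_D\big(\Delta f+|\nabla(f-f^S)|^2\big)+O(N^{-1})\end{aligned}$$
*after a suitable $N$-independent modification of $g$ and $f$ in $D$ for which $\mu(D)=\mu(S)$. Here $k$ refers to $D$.*

For connected $S$, the main terms are exactly the difference between the right sides of (3) for $S^+$ and for $S$. By Lemma 3, §3 and induction on the number of holes, we obtain the following.

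**Corollary 7.** *Theorem 2 holds if $S$ is connected and all components of $X\setminus S$ are discs. On the sphere the error is $O(1/N)$.*

We now prove Proposition 6. Put $\tau=\mu(S)$. Fix $p\in D$ and a holomorphic coordinate $z$ near $\overline D$ with $z(p)=0$.

### 4.1 The cap

For a Jordan domain $D_t\ni p$, let $\varpi_t$ be its harmonic measure seen from $p$.

**Lemma 8.** *There are $t_0>0$ and a smooth family of Jordan domains $(D_t)_{0<t\le\tau}$ with positive normal velocity such that:*

* *$D_\tau=D$, and $D_t=\{|z|^2<t\}$ for $t\le4t_0$;*
* *$\int_0^\tau\varpi_t\,dt$ has a smooth positive density on $\overline D$, which agrees with that of $\mu$ to infinite order on $\partial D$.*

*Proof.* Take a diffeomorphism $\Psi:\overline{\mathbb D}\to\overline D$ equal to the identity near $0$. We seek $\partial D_t=\Psi(\{r(t,\theta)e^{i\theta}\})$.

The density of $\int\varpi_t\,dt$ is the Poisson kernel divided by the normal velocity. Its ratio to the density of $\mu$ is therefore $\mathcal F[r(t,\cdot)]/\partial_tr$, where $\mathcal F[r]>0$ is the Poisson kernel times a smooth function of $(\theta,r,\partial_\theta r)$.

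Poisson kernels depend smoothly on parameters in smooth families of domains. So the $j$-jet in $t$ of $\mathcal F[r(t,\cdot)]$ at $t=\tau$ depends only on the $j$-jet of $r$. Hence the equation $\partial_tr=\mathcal F[r]$ with $r(\tau,\cdot)=1$ has a formal power series solution in $t-\tau$, with smooth coefficients.

Borel's lemma realises this series by a smooth function near $t=\tau$, where $\partial_tr>0$. Continue it to smaller $t$ so that $\partial_tr>0$ throughout and $r=\sqrt t$ near $0$. ∎

Modify $g$ in $D$ so that $\mu_D=\int_0^\tau\varpi_t\,dt$. Then $u=0$ on $D_{4t_0}$. Modify $f$ so that it also vanishes there.

Let $\varphi_t:D_t\to\mathbb D$ be conformal, with $\varphi_t(0)=0$ and $\varphi_t'(0)=1/r_t>0$. Define
$$R_t=-2\int_0^t1_{D_s}\log|\varphi_s|\,ds,\qquad c(t)=2\int_0^t\log r_s\,ds .$$
Then $R_t>0$ in $D_t$ and $R_t=0$ outside. Moreover
$$\Delta R_t=4\pi(\mu_{D_t}-t\delta_p),\qquad R_t(z)+t\log|z|^2\to c(t)\quad(z\to0).$$
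In particular $R_t$ is $C^1$ across $\partial D_t$. If $R^+$ is a confinement for $S^+$, then $R^++R_\tau$ is a confinement for $S$, and we use this one.

### 4.2 Moving particles to $p$

For $0\le m\le n$, let $\mathcal Z^{(m)}$ be the integral (1) with $2n-m$ particles, confinement $R^+$, and $\nu=\sum\delta_{z_i}+m\delta_p-N\mu_{S^+}$. Thus $\mathcal Z^{(0)}=\mathcal Z_N(X,S^+,f)$.

To identify $\mathcal Z^{(n)}$, put $\lambda=N\int_0^\tau(\delta_p-\varpi_t)\,dt$. Then $2G*\lambda=-NR_\tau+\text{const}$. The regularised Green pairing of $\delta_p-\varpi_s$ with $\delta_p-\varpi_t$ equals $-\log r_{\min(s,t)}$. Therefore
$$\log\frac{\mathcal Z^{(n)}}{\mathcal Z_N(X,S,f)}=\mathcal E(\lambda)+\lambda(f)=-N^2\int_0^\tau c(t)\,dt-N\mu_D(f).\tag{8}$$

By (7),
$$\mathcal Z^{(m)}=e^{b_m}\int_{\mathrm{Pic}^{2n+\gamma-1}}\mathcal G(L-mp,w_m)\,dL,\qquad w_m=e^{G_g-2NG*\mu_{S^+}+2mG_p+f-NR^+}\mu,$$
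where the constants $b_m$ satisfy $b_{m+1}-b_m=(2m+1)G_g(p)-2NG*\mu_{S^+}(p)$.

By (5), in a suitable holomorphic frame near $\overline D$, a section $s$ of $L-mp$ is a function $F$ with
$$\|s\|^2dw_m=|F|^2|z|^{2m}e^{-NW+u+f}dA,\qquad \Delta_gW=4,\quad W(0)=0 .$$
Lemma 4 shows that, for each $L$, the ratio of the integrands of $\mathcal Z^{(m)}$ and $\mathcal Z^{(m+1)}$ is
$$h_m=\min\Big\{\int_X\|s\|^2dw_m:\ s\in H^0(L-mp),\ F(0)=1\Big\}.$$
We estimate $h_m$ uniformly in $L$.

Put $t=(m+\frac12)/N$ and $S'=S^+\setminus D_t$. Up to a constant factor,
$$w_m=e^{-2NG*\mu_{S'}}\,e^{-NR_t-G_p+G_g+f-NR^+}\mu .$$
The second exponential is bounded below on $S'$. It is at most $C\sqrt N$ everywhere, because $e^{-NR_t}\le e^{-NR_{1/(2N)}}\le C\sqrt N|z|$ near $p$. So Lemma 5 gives:

$(\ast)$ *A trial section $s_0$, with $\bar\partial s_0$ supported in $S'$ at a fixed distance from $p$, can be made holomorphic without changing $F(0)$, by a correction of $L^2(w_m)$-norm at most $C\|\bar\partial s_0\|_{L^2(w_m)}$.*

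First let $m<m_0:=\lfloor Nt_0\rfloor$. On $D_{4t_0}$ we may change frame so that $W=|z|^2$. Rotational symmetry gives $h_m\ge\int_{D_{4t_0}}|z|^{2m}e^{-N|z|^2}dA$. For the upper bound, apply $(\ast)$ to a cutoff equal to $1$ on $D_{2t_0}$ and supported in $D_{3t_0}$. We obtain
$$h_m=m!\,N^{-m-1}\big(1+O(e^{-cN})\big).\tag{9}$$

### 4.3 The extremal problem for $m\ge m_0$

Let $f_t$ be harmonic in $D_t$ and equal to $f$ on $\partial D_t$. Put $q=\varphi_t'/\varphi_t$. Define holomorphic functions $A,B$ on $D_t$, vanishing at $0$, by
$$2\operatorname{Re}A=W-t\log|z|^2-R_t+c(t),\qquad 2\operatorname{Re}B=\log|zq|-f_t+f_t(0).$$
Extend $A$, $B$ and $q$ smoothly across $\partial D_t$, with bounds uniform in $t$. Their $\bar\partial$-derivatives vanish to infinite order on $\partial D_t$. Put $F_0=e^{NA+B}$.

The function $W-t\log|z|^2-2\operatorname{Re}A+c(t)$ extends $R_t|_{D_t}$ smoothly. It vanishes to second order on $\partial D_t$, where its second normal derivative is $4e^{2u}$. So on a collar $\{|y|<\varepsilon\}$ of fixed size it equals $y^2$, where $y$ is a smooth defining function that is negative in $D_t$. On the collar,
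$$|F_0|^2|z|^{2m}e^{-NW+u+f}=e^{Nc(t)+f_t(0)}\,a\,e^{-Ny^2},$$
where $a$ is smooth and positive, and $a=|q|e^{u+f-f_t}$ inside $D_t$. Let $\|\cdot\|_*$ be the norm of $L^2(ae^{-Ny^2}dA)$ on the collar.

**Lemma 9.** $h_m=e^{Nc(t)+f_t(0)}\,\|1\|_*^2\,\big(1+O(N^{-2})\big)$.

*Proof.* Let $\eta(y)$ be a cutoff supported in the collar and equal to $1$ near $y=0$.

For the upper bound, apply $(\ast)$ to $F_0$, cut off by $\eta$ on the side $y>0$. Its $\bar\partial$-derivative has relative norm $O(N^{-\infty})$. The part of $D_t$ outside the collar contributes exponentially little, since $R_t$ is bounded below there.

For the lower bound, note that $|\nabla y|=\sqrt2e^u$ on $\partial D_t$, so $a=\sqrt2\,q\,\bar\partial y$ there. Hence $a=(\sqrt2\,q+yb)\,\bar\partial y$ on the collar, for a smooth function $b$. Put
$$\Xi=\sqrt2\,q\int_y^\infty\eta(y')e^{-Ny'^2}dy'+\frac{b\,\eta(y)\,e^{-Ny^2}}{2N},$$
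where the integral is continued as a constant to the rest of $D_t$. On the collar,
$$\bar\partial\Xi=\big(-\eta a+O(N^{-1})\big)e^{-Ny^2}.$$
Elsewhere $\bar\partial\Xi=0$, apart from a simple pole of $\Xi$ at $p$.

Let $F$ be any competitor and put $H=F/F_0-1$. Since $H(0)=0$, the product $H\Xi$ is smooth and compactly supported. Thus $\int\bar\partial(H\Xi)\,dA=0$.

Now $\bar\partial H=-(1+H)(N\bar\partial A+\bar\partial B)$. This vanishes in $D_t$. For $y>0$ it is $O(Ny^j)|1+H|$ for every $j$, and there $|\Xi|\le Ce^{-Ny^2}$. By Cauchy–Schwarz,
$$|\langle H,1\rangle_*|\le CN^{-1}\|H\|_*\|1\|_*+O(N^{-\infty})\|1\|_*^2 .$$
Expanding the square gives $\|1+H\|_*^2\ge(1-CN^{-2})\|1\|_*^2$. ∎

### 4.4 The first correction is a total derivative

Use the coordinates $x+i\theta=\log\varphi_t$, and write $g=e^{2v}(dx^2+d\theta^2)$ and $\tilde f=f-f_t$. On the inner side of $\partial D_t$, the integrand of $\|1\|_*^2$ is $\pi^{-1}e^{-NR_t+v+\tilde f}dx\,d\theta$. On the outer side it is a smooth continuation of this.

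From $\Delta R_t=4e^{2v}$ we get, with coefficients evaluated at $x=0$,
$$R_t=e^{2v}\Big[2x^2+\tfrac43v_xx^3+\tfrac13\big(v_{xx}+2v_x^2-v_{\theta\theta}-2v_\theta^2\big)x^4\Big]+O(x^5).$$
Apply Laplace's method in $x$. The leading term is $\sqrt{\pi/(2N)}$. The relative correction is $(4Ne^{2v})^{-1}$ times
$$\tfrac12(v_x+\tilde f_x)^2+\tfrac12(v_{xx}+\tilde f_{xx})-v_x(v_x+\tilde f_x)-\tfrac14\big(v_{xx}+2v_x^2-v_{\theta\theta}-2v_\theta^2\big)+\tfrac56v_x^2 .$$
Put $V=\frac12e^{-2v}|_{x=0}$, and note that $\tilde f_{xx}=\Delta f$ at $x=0$. Then
$$\log h_m=Nc(t)+f_t(0)+\tfrac12\log\tfrac{2\pi}N+\frac{a_1(t)}N+O(N^{-2}),\tag{10}$$
$$a_1=\frac1{4\pi}\int_0^{2\pi}V\Big[\tfrac12\big(\tilde f_x^2+\Delta f\big)+\tfrac14\Delta v-\tfrac16\big(v_x^2-3v_\theta^2\big)\Big]d\theta .$$

The function $\hat v=v-x$ is the logarithmic conformal factor of $g$ pulled back to $\mathbb D$. Define
$$\Lambda(t)=\int_{\mathbb D}|\nabla\hat v|^2+2\int_0^{2\pi}\hat v\,d\theta,$$
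$$\Phi(t)=-\frac{\Lambda(t)}{24\pi}+\frac1{16\pi}\int_{D_t}\Delta u+\frac1{8\pi}\int_{D_t}\big(\Delta f+|\nabla\tilde f|^2\big).$$

**Lemma 10.** $a_1=\Phi'+c''/24$.

*Proof.* Since $\partial_t\mu_{D_t}=\varpi_t=d\theta/2\pi$, the normal velocity of $\partial D_t$ in the coordinates $(x,\theta)$ is $V$. Hence the last two terms of $\Phi$ differentiate to the first two terms of $a_1$. Here we use that $\partial_t\tilde f$ is harmonic and that $\tilde f=0$ on $\partial D_t$.

Let $\psi(w)=\varphi_t^{-1}(e^w)$ with $w=x+i\theta$. The Loewner–Kufarev equation reads $\partial_t\psi=P\psi'$, where $P$ is holomorphic in $e^w\in\mathbb D$ and has boundary values $V+iV^*$. It gives
$$c''=2(\log r_t)'=\frac1\pi\int V\,d\theta,\qquad \partial_t\hat v=2\operatorname{Re}(P\,\partial_w\hat v)+\operatorname{Re}(P+P').$$
The first term of $\partial_t\hat v$ is transport by a conformal vector field. It changes the Dirichlet integral at the rate $\int V|\nabla\hat v|^2d\theta$. The second term is harmonic, with normal derivative $V^*_\theta-V_{\theta\theta}$. Therefore
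$$\Lambda'=\int\Big[V\big((v_x-1)^2+v_\theta^2\big)+2v\,(V^*_\theta-V_{\theta\theta})+2\big(Vv_x+V^*v_\theta\big)\Big]d\theta .$$
The terms containing $V^*$ cancel. Since $V_\theta=-2Vv_\theta$, we have $\int vV_{\theta\theta}\,d\theta=2\int Vv_\theta^2\,d\theta$. So $\Lambda'=\int V(v_x^2-3v_\theta^2)\,d\theta+\pi c''$, which proves the lemma. ∎

### 4.5 Summation

Put $t_1=m_0/N$. For $t\le t_1$ we have $c(t)=t\log t-t$ and $\Phi(t)=-\frac1{12}\log t$. By (9) and the asymptotics of the Barnes function,
$$\sum_{m<m_0}\log h_m=N^2\!\int_0^{t_1}\!c+\frac{m_0}2\log\frac{2\pi}N-\frac{\log N}{12}+\zeta'(-1)+\Phi(t_1)+O(N^{-1}).$$

For $m\ge m_0$, sum (10) by the midpoint rule. The quantity $Nc(t)+c''(t)/(24N)$ equals $N^2\int_{m/N}^{(m+1)/N}c$ up to $O(N^{-3})$. Also $\int_0^\tau f_t(0)\,dt=\mu_D(f)$. With Lemma 10 we obtain, uniformly in $L$,
$$\sum_{m<n}\log h_m=N^2\!\int_0^\tau\! c+N\mu_D(f)+\frac n2\log\frac{2\pi}N-\frac{\log N}{12}+\zeta'(-1)+\Phi(\tau)+O(N^{-1}).$$
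By uniformity in $L$, the right side also equals $\log(\mathcal Z^{(0)}/\mathcal Z^{(n)})$. Its first two terms cancel against (8).

Finally, (4) and Gauss–Bonnet give
$$-\frac{\Lambda(\tau)}{24\pi}=\frac12\log\frac{\det\Delta_D}{\det\Delta_{\mathbb D}}+\frac1{8\pi}\int_D\Delta u,\qquad \int_D\Delta u=\int_{\partial D}k\,ds-2\pi .$$
Together with (2), this proves Proposition 6. ∎

## 5. Tightness of the exterior field

Now let $S\ne X$ be any smooth droplet. Fix thin neighbourhoods $S\subset U\Subset U'$, with components $U_j\Subset U_j'$ around $S_j$. By Lemma 3 we may take $R=\infty$ off $U$. In this section $\mathbb E$ refers to the Gibbs measure of (1).

**Lemma 11.** *There is a random variable $\mathcal V$, with $\mathbb E\mathcal V\le C$ uniformly in large $N$, such that $|\nu(\phi)|\le\mathcal V\sup_{U'}|\phi|$ for every $\phi$ harmonic in $U'$.*

*Proof.* Let $\eta\in C_c^\infty(U')$ equal $1$ near $\overline U$. Put $J=\operatorname{supp}\nabla\eta$ and fix $z'\in J$. Then
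$$\nu(\phi)=\frac1{2\pi}\int_J\big(G*\nu-G*\nu(z')\big)\,\Delta(\eta\phi).$$
So it suffices to prove
$$\mathbb E\,e^{2G*\nu(z)-2G*\nu(z')}\le C\qquad\text{for all }z,z'\in J.\tag{11}$$

Let $\deg L=n+\gamma$ and $|s|^2=\|s\|^2e^{-2NG*\mu_S}$. We claim that, uniformly in $L$ and $p\in J$,
$$\min\Big\{\int_U|s|^2e^{-NR}d\mu:\ s\in H^0(L),\ |s(p)|=1\Big\}\asymp N^{-1/2}.\tag{12}$$
Let $\Omega$ be the component of $X\setminus S$ containing $p$. Choose a smooth $b$ with $\Delta b=4\pi\gamma\alpha$ near $\overline\Omega$. Then the metric $|\cdot|^2e^b$ is flat on $\Omega$.

*Lower bound in (12).* The function $|s|^2e^b$ is subharmonic in $\Omega$. So for small $r$, $|s(p)|^2$ is at most $C$ times the integral of $|s|^2$ over the curves $\{\operatorname{dist}(\cdot,S)=r\}\cap\Omega$. Integrate over $0<r<N^{-1/2}$, where $NR\le C$.

*Upper bound in (12).* The monodromy of a flat unitary line bundle on $\Omega$ lies in a compact torus. By the Behnke–Stein theorem, there is a finite-dimensional space of functions harmonic near $\overline\Omega$ that realises all conjugate periods. Hence $L|_\Omega$ has a holomorphic section $s_0$ such that $\log|s_0|^2+b$ lies in a fixed bounded subset of that space.

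After normalising $|s_0(p)|=1$, we have $|s_0|+|\nabla s_0|\le C$ on $\overline\Omega$, where $\nabla$ is the Chern connection of $|\cdot|$. Continue $s_0$ into $S$ by parallel transport along normals, and cut it off at distance $N^{-1/2}$. The curvature is $O(N)$, so $|s_0|\le C$ and $|\nabla s_0|\le C\sqrt N$ in this layer. Lemma 5 gives a holomorphic $s$ with $s(p)=s_0(p)$ and $\int|s-s_0|^2d\mu\le CN^{-1/2}$. Since also $\int|s_0|^2e^{-NR}d\mu\le CN^{-1/2}$, this proves (12).

Now let $w=e^{G_g-2NG*\mu_S+f-NR}\mu$ and $w'=e^{-2G_{z'}}w$. These measures are comparable. Apply Lemma 4 to $(L,w')$ at $z$ and at $z'$, and use (12):
$$\frac{\mathcal G(L-z,\,e^{2G_z-2G_{z'}}w)}{\mathcal G(L-z',\,w)}=\frac{h(L,w',z')}{h(L,w',z)}\asymp e^{2NG*\mu_S(z)-2NG*\mu_S(z')}.$$
Multiply by the denominator and average over $L$ using (7). This gives (11). ∎

## 6. Gluing: proof of Theorem 2

### 6.1 Decoupling

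Glue discs conformally to the boundary collars of a neighbourhood of $\overline{U_j'}$, and extend $g$ smoothly. This gives a closed surface $X_j$ such that $X_j\setminus S_j$ is a union of discs. Corollary 7 applies to $(X_j,S_j)$.

Let $Y=\bigsqcup X_j$. Let $G_Y$ be the Green function of $X_j$ on $X_j\times X_j$, and zero between different components. The kernel $T=G-G_Y$ is smooth on $\overline{U'}\times\overline{U'}$. For a distribution $\xi$, write $T(\xi)=\iint T\,d\xi\,d\xi$.

Suppose that $n_j$ particles lie in $U_j$. With $\tau_j=\mu(S_j)$, put
$$\delta_j=n_j-N\tau_j,\qquad N_j=\frac{n_j}{\tau_j},\qquad \beta=\sum_j\frac{\delta_j}{\tau_j}\mu_{S_j},\qquad \nu^\circ=\nu-\beta .$$
Then $\sum\delta_j=0$, and $\nu^\circ$ has mass zero on each $U_j$.

Fix points $o_j\in S_j$. In $T(\nu^\circ)$ we may replace $T$ on $U_i'\times U_j'$ by
$$T(z,w)-T(o_i,w)-T(z,o_j)+T(o_i,o_j),$$
and we do so. The new kernel is harmonic in each variable. Lemma 11 therefore gives
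$$|\delta_j|\le\mathcal V,\qquad |T(\nu^\circ)|\le C\mathcal V^2.\tag{13}$$

On $U_j$ put $\phi_\delta=2G*\beta+(\delta_j/\tau_j)R$. This function is $C^1$ and has a smooth Laplacian, so it is smooth. Extend $f$ and $\phi_\delta$ smoothly from $\overline U$ to $Y$, linearly in $\delta$.

Expanding $\mathcal E(\nu^\circ+\beta)$ shows that the filling $(n_j)$ contributes to $\mathcal Z_N$ exactly
$$e^{\mathcal E(\beta)+\beta(f)}\ \prod_j\mathcal Z_{N_j}(X_j,S_j,f+\phi_\delta)\ \ \mathbb E_\delta\,e^{T(\nu^\circ)}.\tag{14}$$
Here $\mathbb E_\delta$ refers to the product of the Gibbs measures on the surfaces $X_j$.

### 6.2 Passing to the limit

The function $\Theta$ is continuous, positive and periodic. So it suffices to consider a subsequence along which all $N\tau_j$ converge modulo $1$. The possible values of $\delta$ then converge to a translated lattice.

For bounded $\delta$, Corollary 7 and $\sum\delta_j=0$ give $\prod_j\mathcal Z_{N_j}(X_j,S_j,0)\sim\mathcal Z^0_N$, where
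$$\log\mathcal Z_N^0=\frac n2\log\frac{2\pi}N-\frac\chi{12}\log N+\kappa\chi+\frac3{16\pi}\int_\Gamma k\,ds+\sum_j\mathcal P(X_j,S_j).$$
Let $\xi$ be the Gaussian random distribution with
$$\log\mathbb Ee^{\xi(\phi)}=\frac1{8\pi}\int_S\Delta\phi+\frac1{8\pi}\int_Y|\nabla\phi^Y|^2,$$
where $\phi^Y$ is the harmonic extension of $\phi|_S$ to $Y$.

By Corollary 7, the Laplace transforms of $\nu^\circ$ under $\mathbb E_\delta$ converge to those of $\xi$ tilted by $e^{\xi(f+\phi_\delta)}$. By convexity, this convergence is locally uniform on finite-dimensional spaces of test functions. In particular $\delta$ may vary with $N$.

The Banach–Steinhaus theorem on $C^\infty(Y)$ now gives $\mathbb E_\delta\,\nu^\circ(\phi)^2\le C\|\phi\|_{C^r}^2$ for some $r$. Extend $T$ smoothly to $Y\times Y$ and expand it in products of Laplace eigenfunctions. The coefficients decay rapidly, so the tails of the resulting series for $T(\nu^\circ)$ are uniformly small in $L^1$. Hence $T(\nu^\circ)$ converges in law to $T(\xi)$ under the tilted measure.

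Truncate the sum of the terms (14) by keeping only $|\delta|\le M$ and replacing $e^{T}$ by $e^{\min(T,M)}$. For $M$ outside a discrete set, the truncated sum divided by $\mathcal Z^0_N$ converges to its Gaussian analogue. By (13), the truncation removes a fraction of $\mathcal Z_N$ that tends to $0$ as $M\to\infty$, uniformly in $N$. Monotone convergence gives
$$\frac{\mathcal Z_N}{\mathcal Z^0_N}\longrightarrow\sum_\delta\mathcal J(\delta),\qquad \mathcal J(\delta)=\mathbb E\exp\big(T(\xi)+\xi(f+\phi_\delta)+\mathcal E(\beta)+\beta(f)\big).\tag{15}$$

### 6.3 The Gaussian integral

The mean of $\xi$ annihilates $\phi_\delta$ and all functions harmonic in $S$. It therefore contributes only the factor $\exp(\frac1{8\pi}\int_S\Delta f)$, and we now take $\xi$ centred. The restrictions of $\xi$ to functions vanishing on $\Gamma$ and to functions harmonic in $S$ are independent.

**The interior part.** Put $a=f|_\Gamma$. Let $f_0$ be $f|_S$ minus the harmonic extension of $a$ to $S$. Let $\psi$ solve $\Delta\psi=2\pi\beta$ in $S$ with $\psi=0$ on $\Gamma$, and extend it by zero.

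On $X$ we then have $\Delta\psi=2\pi(\beta-\hat\beta)$, where $\hat\beta$ is the balayage of $\beta$ onto $\Gamma$. Thus
$$G*\beta=\psi+G*\hat\beta+\text{const},\qquad \mathcal E(\beta)=\beta(\psi)+\mathcal E(\hat\beta).$$
Integration by parts gives
$$\mathbb E\exp\big(\xi(f_0+2\psi)+\beta(\psi)+\beta(f_0)\big)=\exp\Big(\frac1{8\pi}\int_S|\nabla f_0|^2\Big).$$

**The boundary part.** Let $\mathcal N$ be the Neumann jump operator on $L^2(\Gamma,ds)$. That is, $\langle a,\mathcal Na\rangle$ is the Dirichlet integral over $X$ of the function that equals $a$ on $\Gamma$ and is harmonic off $\Gamma$. Let $\mathcal N_0=\bigoplus\mathcal N_j$ be the same operator for $Y$. These are elliptic pseudodifferential operators with the same full symbol, so their difference is smoothing.

Let $\mathcal H=1^\perp$. Let $\mathcal H_0\subset\mathcal H$ be the orthogonal complement of the functions $1_{\partial S_j}$, and let $\Pi$ be the projection onto $\mathcal H_0$. For smooth $\lambda\in\mathcal H$ we have $\mathcal E(\lambda)=-2\pi\langle\lambda,\mathcal N^{-1}\lambda\rangle$, and likewise on $Y$.

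The harmonic part of $\xi$ is a field on $\Gamma$ with covariance $\mathcal N_0/4\pi$, and
$$T(\xi)=-2\pi\big\langle\xi,(\Pi\mathcal N^{-1}\Pi-\mathcal N_0^{-1})\xi\big\rangle .$$
The operator $\mathcal N_0^{1/2}\Pi\mathcal N^{-1}\Pi\mathcal N_0^{1/2}$ on $\mathcal H_0$ is positive definite and differs from the identity by a smoothing operator. So the standard Gaussian formula evaluates the remaining factor of $\mathcal J(\delta)$ as
$$\det{}_{\mathcal H_0}\big(\mathcal N_0\Pi\mathcal N^{-1}\Pi\big)^{-1/2}\ \exp\max_{\lambda\in\hat\beta+\mathcal H_0}\Big(\langle\lambda,a\rangle-2\pi\langle\lambda,\mathcal N^{-1}\lambda\rangle\Big).$$

The constraint says that $\lambda$ has mass $\delta_j$ on $\partial S_j$. The unconstrained maximiser $\mathcal Na/4\pi$ has masses $\mathsf m_j(f)$, and $4\pi\mathsf C_{ij}=\langle1_{\partial S_i},\mathcal N1_{\partial S_j}\rangle$. Identifying $\delta$ with $(\delta_j)_{j<\ell}$, the maximum is therefore
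$$\frac{\langle a,\mathcal Na\rangle}{8\pi}-\frac12\big(\delta-\mathsf m(f)\big)\cdot\mathsf C^{-1}\big(\delta-\mathsf m(f)\big).$$
Note also that $\int_S|\nabla f_0|^2+\langle a,\mathcal Na\rangle=\int_X|\nabla f^S|^2$.

**The determinant.** Let $\mathcal H_1=\mathcal H\ominus\mathcal H_0$, and let $\mathcal N_{11}$ be the compression of $\mathcal N$ to $\mathcal H_1$. The projections to $\mathcal H$ of the functions $1_{\partial S_j}$, $j<\ell$, form a basis of $\mathcal H_1$. Its Gram determinant is $\prod_{j\le\ell}|\partial S_j|/|\Gamma|$, where $|\cdot|$ denotes length.

For a smoothing perturbation, the ratio of zeta determinants is the Fredholm determinant. The Schur complement formula then gives
$$\frac{\det'\mathcal N}{\det'\mathcal N_0}=\frac{\det\mathcal N_{11}}{\det_{\mathcal H_0}(\mathcal N_0\Pi\mathcal N^{-1}\Pi)},\qquad \det\mathcal N_{11}=\frac{|\Gamma|\det(4\pi\mathsf C)}{\prod_j|\partial S_j|}.$$

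The gluing formula of Burghelea, Friedlander and Kappeler [BFK] states that
$$\frac{\det'\Delta_X}{\operatorname{Area}(X)\det\Delta_S\det\Delta_{X\setminus S}}=c_\Gamma\,\frac{\det'\mathcal N}{|\Gamma|},$$
where $\log c_\Gamma$ is the integral over $\Gamma$ of a local expression in the metric. Apply it to $X$ and to each $X_j$. The factors $c_\Gamma$ and $\det\Delta_S$ cancel, and we obtain
$$\det{}_{\mathcal H_0}\big(\mathcal N_0\Pi\mathcal N^{-1}\Pi\big)^{-1/2}=\det(2\pi\mathsf C)^{-1/2}\exp\Big(\mathcal P(X,S)-\sum_j\mathcal P(X_j,S_j)\Big).$$

Altogether,
$$\mathcal J(\delta)=\mathsf p\big(\delta-\mathsf m(f)\big)\exp\Big(\mathcal P(X,S)-\sum_j\mathcal P(X_j,S_j)+\frac1{8\pi}\int_S\Delta f+\frac1{8\pi}\int_X|\nabla f^S|^2\Big).$$
Summing over $\delta$ in (15) proves Theorem 2. ∎

## 7. The plane: proof of Theorem 1

By Frostman's theorem, $\sigma=1_Se^{2u}dA$. The function $R$ of Theorem 1 is a confinement, by hypothesis 3, lower semicontinuity, and boundary regularity for harmonic functions.

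Choose $v\in C^\infty(\widehat{\mathbb C})$ equal to $u$ near $S$. Take $g=e^{2v}g_0$ and $f=-v$. Write $g_0=e^{2u_0}|dz|^2$, and use $R_N=R+u_0/N$ in (1).

On the large disc $R_N=R$. Outside it, the growth assumption gives $R/2\le R_N\le2R$ for large $N$. So Lemma 3 and monotonicity show that this dependence on $N$ is harmless.

Since $\nu$ is neutral, we may compute $\mathcal E(\nu)$ with the kernel $\log|z-w|$ and the diagonal value $-(v+u_0)$. This gives the exact identity
$$\mathcal Z_N(\widehat{\mathbb C},S,-v)=e^{IN^2+N\int u\,d\sigma}\,\frac{Z_N}{N!}.$$

We now express the terms of (3) in Euclidean quantities, using (4) for the first line:
$$\begin{aligned}\mathcal P_g-\mathcal P_{g_0}&=-\frac1{24\pi}\int_S|\nabla u|^2-\frac1{12\pi}\int_\Gamma ku\,ds-\frac1{8\pi}\int_\Gamma\partial_nu\,ds,\\ \frac3{16\pi}\int_\Gamma k_g\,ds_g&=\frac{3\chi}8+\frac3{16\pi}\int_\Gamma\partial_nu\,ds,\\ \frac1{8\pi}\int_S\Delta f+\frac1{8\pi}\int_{\widehat{\mathbb C}}|\nabla f^S|^2&=-\frac1{8\pi}\int_\Gamma\partial_nu\,ds+\frac1{8\pi}\int_{\mathbb C}|\nabla u^S|^2 .\end{aligned}$$

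Add these and use (2). We obtain the formula of Theorem 1 with the extra additive constant $\mathcal P_{g_0}(\widehat{\mathbb C},\overline{\mathbb D})-\frac12\log\det\Delta_{\mathbb D}$, which does not depend on $Q$. To evaluate it, take $Q=|z|^2$. Then
$$\log\frac{Z_N}{N!}=\sum_{j<N}\log\frac{j!}{N^{j+1}}=-\frac34N^2-\frac N2\log\frac N{2\pi}-\frac{\log N}{12}+\zeta'(-1)+o(1),$$
so the extra constant is zero.

If $S$ is connected, all components of $\widehat{\mathbb C}\setminus S$ are discs, and Corollary 7 gives the error $O(1/N)$. ∎

## References

* [ACC] Y. Ameur, C. Charlier, J. Cronvall, *Free energy and fluctuations in the random normal matrix model with spectral gaps*, arXiv:2312.13904.
* [AHM] Y. Ameur, H. Hedenmalm, N. Makarov, *Random normal matrices and Ward identities*, Ann. Probab. 43 (2015).
* [BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, Adv. Theor. Math. Phys. 23 (2019).
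* [BFK] D. Burghelea, L. Friedlander, T. Kappeler, *Meyer–Vietoris type formula for determinants of elliptic differential operators*, J. Funct. Anal. 107 (1992).
* [BG] G. Borot, A. Guionnet, *Asymptotic expansion of beta matrix models in the multi-cut regime*, arXiv:1303.1045.
* [BGS] J.-M. Bismut, H. Gillet, C. Soulé, *Analytic torsion and holomorphic determinant bundles I–III*, Comm. Math. Phys. 115 (1988).
* [BKS] S.-S. Byun, N.-G. Kang, S.-M. Seo, *Partition functions of determinantal and Pfaffian Coulomb gases with radially symmetric potentials*, Comm. Math. Phys. 401 (2023).
* [Bo] L. Bourgoin, *Free energy of the Coulomb gas in the determinantal case on Riemann surfaces*, arXiv:2508.20598.
* [BSY] S.-S. Byun, S.-M. Seo, M. Yang, *Free energy expansions of a conditional GinUE and large deviations of the smallest eigenvalue of the LUE*, Comm. Pure Appl. Math. (2025).
* [By] S.-S. Byun, *Anomalous free energy expansions of planar Coulomb gases: multi-component and conformal singularity*, arXiv:2508.00316.
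* [BYY] S.-S. Byun, M. Yang, E. Yoo, *Free energy expansion of determinantal Coulomb gases in the quadratic fields with a point charge*, arXiv:2605.29594.
* [De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. École Norm. Sup. 15 (1982).
* [Fa] G. Faltings, *Calculus on arithmetic surfaces*, Ann. of Math. 119 (1984).
* [Fay] J. Fay, *Kernel functions, analytic torsion, and moduli spaces*, Mem. Amer. Math. Soc. 464 (1992).
* [Fi] S. Finski, *On the full asymptotics of analytic torsion*, J. Funct. Anal. 275 (2018).
* [He] H. Hedenmalm, *Soft Riemann–Hilbert problems and planar orthogonal polynomials*, Comm. Pure Appl. Math. 77 (2024).
* [HW] H. Hedenmalm, A. Wennman, *Planar orthogonal polynomials and boundary universality in the random normal matrix model*, Acta Math. 227 (2021).
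* [JMP] B. Jancovici, G. Manificat, C. Pisani, *Coulomb systems seen as critical systems: finite-size effects in two dimensions*, J. Stat. Phys. 76 (1994).
* [KMMW] S. Klevtsov, X. Ma, G. Marinescu, P. Wiegmann, *Quantum Hall effect and Quillen metric*, Comm. Math. Phys. 349 (2017).
* [LS] T. Leblé, S. Serfaty, *Large deviation principle for empirical fields of log and Riesz gases*, Invent. Math. 210 (2017).
* [MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser (2007), §4.1; and *Berezin–Toeplitz quantization on Kähler manifolds*, J. Reine Angew. Math. 662 (2012).
* [OPS] B. Osgood, R. Phillips, P. Sarnak, *Extremals of determinants of Laplacians*, J. Funct. Anal. 80 (1988).
* [Ro] N. Rougerie, *Free-energy variations for determinantal 2D plasmas with holes*, arXiv:2510.01745.
* [RW] J. Ross, D. Witt Nyström, *Applications of the duality between the homogeneous complex Monge–Ampère equation and the Hele-Shaw flow*, Ann. Inst. Fourier 69 (2019).
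* [Sh] M. Shcherbina, *Fluctuations of linear eigenvalue statistics of β matrix models in the multi-cut regime*, J. Stat. Phys. 151 (2013).
* [SY] S. Shen, J. Yu, *Geometric Zabrodin–Wiegmann conjecture for integer quantum Hall states*, Comm. Math. Phys. (2025).
* [We] R. Wentworth, *Gluing formulas for determinants of Dolbeault Laplacians on Riemann surfaces*, arXiv:1008.2914.
* [Wei] W. Weisberger, *Conformal invariants for determinants of Laplacians on Riemann surfaces*, Comm. Math. Phys. 112 (1987).
* [ZW] A. Zabrodin, P. Wiegmann, *Large-N expansion for the 2D Dyson gas*, J. Phys. A 39 (2006).
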